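\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title{Searching without Free Feedback:\\ The Interactive Capacity of the Binary Symmetric Channel at Low Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an agent who locates a leaf of a binary tree by putting one-bit questions to a responder, where each question and each answer may depend on all the previous ones. We ask how many uses of a noisy channel it takes to complete such a dialogue. For binary symmetric channels with crossover probabilities $p_A$ and $p_B$ in the two directions, used in a predetermined order and without feedback, we show that the maximal rate is $1-\sqrt p+O(p^{4/7})$, where $p=p_A+p_B$. In particular, the interactive capacity of a binary symmetric channel with crossover probability $\alpha$, for alternating protocols, is $1-(1+o(1))\sqrt{2\alpha}$. This proves the square-root law conjectured by Haeupler in 2014 and identifies its constant. We also show that the rate stays strictly below Shannon capacity at every noise level, even with feedback and with measurement dependent noise.
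\end{abstract}

\section{Introduction}
Suppose an agent wishes to locate a target by interrogating a remote responder. The agent has a plan that tells him which of two questions to ask next, given everything said so far. The responder has a yes/no answer for every situation that can arise. Neither knows what the other holds. Over a clean line, the search ends after $n$ bits have been exchanged. How many bits does it take when the line is noisy?

In the search problem of Kaspi, Shayevitz and Javidi \cite{KSJ}, the answer is given by a Shannon capacity. There the noise depends on the size of the probed region, and an adaptive agent attains the capacity of the best available channel, which a non-adaptive agent generally cannot do. Two features of that model make this possible. The agent needs to adapt only a few times, so long block codes can be used in between. Moreover, his questions are free and noiseless, which amounts to perfect feedback.

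Here we ask what adaptivity costs without these two features: the search adapts at every bit, and questions occupy the line just as answers do. This is the problem of the \emph{interactive capacity} of a channel. We solve it to first order at low noise, and we show that the cost is positive at all noise levels.

\subsection{Previous Works}
Searching with randomly corrupted answers goes back to R\'enyi \cite{Renyi}. With free questions it is equivalent to channel coding with feedback \cite{Horstein,BZ}. Its rate is then the Shannon capacity, which feedback does not increase \cite{Shannon}, and its reliability was found by Burnashev \cite{Burnashev}. It was shown in \cite{KSJ} that feedback can increase the rate once the noise is measurement dependent.

The simulation of a general dialogue over a noisy channel was introduced by Schulman \cite{Schulman}, who achieved a constant fraction of capacity. Ben-Yishai, Kim, Ordentlich and Shayevitz \cite{BKOS} obtained the fraction $0.0302$ for all binary-input symmetric channels. For a binary symmetric channel (BSC) with a small crossover probability $\alpha$, Kol and Raz \cite{KR} achieved the rate $1-O(\sqrt{h(\alpha)})$ for protocols in which the parties alternate. They proved a converse of the same order, but for a protocol that does not alternate. The converse of Efremenko, Kol, Paramonov and Saxena \cite{EKPS} also relies on non-alternating protocols.

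Haeupler \cite{Haeupler} showed that alternating protocols escape the converse of \cite{KR}. He achieved the rate $1-O(\sqrt\alpha)$ and conjectured that this order is optimal; see also the survey \cite{Gelles}. With noiseless feedback, Gelles and Haeupler \cite{GH} achieved the higher rate $1-O(h(\alpha))$. To our knowledge, the only converse available for alternating protocols has been the Shannon capacity $1-h(\alpha)$.

\subsection{Our Contributions}
Our main result is that the maximal rate for alternating protocols is $1-\sqrt{2\alpha}+O(\alpha^{4/7})$. As in \cite{KR}, and in the schemes of \cite{Haeupler}, the order of speakers on the noisy channel is predetermined. Both the converse and the constant in the direct part are new. Combined with \cite{GH}, the converse shows that feedback strictly increases the rate of a dialogue at low noise, although the noise is memoryless and measurement independent. The square-root loss persists when only the answers are noisy.

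Our second result restores the feedback and allows the measurement dependent channels of \cite{KSJ}. The rate is then still strictly below the capacity of the best channel. In particular, the interactive capacity of the BSC is below its Shannon capacity for every $\alpha\in(0,\frac12)$.

Several ingredients are known. Charging a scheme for information about edges off the correct path is an idea of \cite{KR}. The product form of the posterior, and the resulting cut-and-paste property, are standard in communication complexity \cite{BJKS}. The heuristic behind the square root is from \cite{Haeupler}. Our scheme combines recursive rewinding \cite{KR}, Hamming syndromes \cite{BKOS}, and signaling by a rare string \cite{GH}. The new steps are Lemma~\ref{lem:order}, by which an efficient scheme must reveal the dialogue in order, and the resulting sharp estimate of the cost of one channel error.

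\subsection{Organization}
Section~\ref{sec:prelim} defines the problem and proves two lemmas used in both converses. Section~\ref{sec:main} treats the BSC without feedback, and Section~\ref{sec:fb} treats feedback and general channels. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Logarithms are to base $2$, and $h$ is the binary entropy function. Binary strings are also called \emph{nodes}, and the length $|v|$ of a node is its \emph{depth}. The $j$th bit of $v$ is $v_j$, its prefix of length $j$ is $v^j$, and its children are $v0$ and $v1$. Constants in $O(\cdot)$ are absolute. We use Doob's inequality, $\Pr(\max_{t\le N}M_t\ge x)\le \E M_N/x$ for a nonnegative submartingale $M_t$.

\subsection{Setup}
Among the nodes of depth less than $n$, the agent owns those of even depth and the responder owns those of odd depth. The agent holds a \emph{table} $A$ that assigns a bit to each of his nodes, and the responder holds such a table $B$. The \emph{dialogue} $\pi\in\{0,1\}^n$ is defined by letting $\pi_{k+1}$ be the bit assigned to $\pi^k$. Any protocol in which two parties alternately send one bit has this form once its inputs are fixed.

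A table is \emph{consistent} with a node $v$ if it assigns $v_{j+1}$ to every proper prefix $v^j$ owned by its holder. Thus $v$ is a prefix of $\pi$ exactly when both tables are consistent with $v$.

A \emph{scheme} has $N$ slots, each assigned in advance to one party, its \emph{speaker}. The assignment need not alternate. In slot $t$ the speaker sends a bit $X_t$, computed from his table, the bits he has received, and private or common randomness. The other party receives $X_t\oplus Z_t$. The $Z_t$ are independent of each other, of the tables and of the parties' randomness. The probability $p_t=\Pr(Z_t=1)$ is $p_A$ in the agent's slots and $p_B$ in the responder's.

The scheme has error probability $\eps$ if, for all tables, both parties output $\pi$ with probability at least $1-\eps$. The \emph{maximal rate} $R(p_A,p_B)$ is the supremum of the numbers $R$ for which there are schemes with $n/N\ge R$, $n\to\infty$ and $\eps\to0$.

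\begin{example}\label{ex:sym}
If $p_A=p_B=\alpha$, the maximal rate is the interactive capacity of the BSC for alternating protocols.
\end{example}
\begin{example}\label{ex:renyi}
If $p_A=0$ and $p_B=\alpha$, only the answers are corrupted, as in R\'enyi's game. The responder does not know which ones, unless the agent spends slots on telling him.
\end{example}

\subsection{An Outside Observer}\label{sec:obs}
In both converses we draw all table entries independently and uniformly. We then fix the parties' randomness to a value for which the average error probability is at most $\eps$. An \emph{observer} sees a symbol $O_t$ in slot $t$, and $\F_t$ denotes the $\sigma$-field generated by $O_1,\dots,O_t$. We require three properties:
\begin{itemize}
\item the speaker of slot $t$ is determined by $\F_{t-1}$;
\item the law of $O_t$ given $(A,B,\F_{t-1})$ does not depend on the listener's table;
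\item each party's output is a function of his table and $O^N$.
\end{itemize}
By Bayes' rule and induction, $A$ and $B$ are independent given $\F_t$, and slot $t$ changes only the posterior of the speaker's table.

Let $a_t(v)$ and $b_t(v)$ be the probabilities, given $\F_t$, that $A$ and $B$ respectively are consistent with $v$. Then $v$ is a prefix of $\pi$ with posterior probability $a_t(v)b_t(v)$. For a node $v$ of the agent, define
\[
g_t(v)=a_t(v)\left[1-h\!\left(\frac{a_t(v1)}{a_t(v)}\right)\right],\qquad
w_t(v)=(1-b_t(v))\,g_t(v),
\]
with $g_t(v)=0$ if $a_t(v)=0$. For a node of the responder, exchange $a$ and $b$. Here $g_t(v)$ measures what is known about the entry at $v$, and $w_t(v)$ is the part of this knowledge that is wasted because the other party does not lead to $v$. For $0\le k<n$ put
\[
G_t(k)=\sum_{|v|=k}g_t(v),\qquad W_t(k)=\sum_{|v|=k}w_t(v),
\]
and let $\Omega=\sum_{k}\E W_N(k)$ be the total waste. Note that $G_0(k)=0$, and that $G_t(k)$ depends only on the posterior of the table of the owner of depth $k$. Writing $H_t$ for entropy under the posterior given $\F_t$, conditional independence gives
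\begin{equation}\label{eq:useful}
G_t(k)-W_t(k)=1-H_t(\pi_{k+1}\mid\pi^k).
\end{equation}

\begin{lemma}\label{lem:budget}
Each $W_t(k)$ is a nonnegative submartingale in $t$. Moreover, $H(\pi\mid O^N)\le 1+2\eps n$ and
\begin{equation}\label{eq:budget}
\Omega\le I(A,B;O^N)-n+1+2\eps n .
\end{equation}
\end{lemma}
\begin{proof}
Let $v$ be a node of the agent; the other case is symmetric. The pair $(a_t(v0),a_t(v1))$ is a martingale with sum $a_t(v)$, and $g_t(v)$ is a convex function of this pair. So $g_t(v)$ is a submartingale, while $1-b_t(v)$ is a martingale. Both are nonnegative. In each slot one of them stays unchanged, and which one is known beforehand. Hence their product is a submartingale.

Given $O^N$, draw a fresh table $A'$ from the posterior of $A$, and compute the agent's output from $(A',O^N)$. The triple $(A',B,O^N)$ has the law of $(A,B,O^N)$. This guess therefore equals the responder's output with probability at least $1-\eps$, and equals $\pi$ with probability at least $1-2\eps$. Fano's inequality gives the entropy bound.

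Finally, list the entries of $A$ in order of depth. Whether $A$ is consistent with $v$ is determined by the entries listed before $v$. Hence the entropy $H_N$ of the entry at $v$, given the earlier entries, is at most $1-g_N(v)$. The same holds for $B$, so the chain rule gives $\sum_k\E G_N(k)\le I(A,B;O^N)$. By \eqref{eq:useful}, the left side equals $\Omega+n-H(\pi\mid O^N)$.
\end{proof}

Fix $0<\eta\le 1/100$, and let $\kappa=(1-\eta)(1-h(\eta))>\frac12$. A node $v$ is \emph{settled} at time $t$ if $a_t(v)\ge1-\eta$ and $b_t(v)\ge1-\eta$. In that case $v$ is a prefix of $\pi$ with posterior probability at least $1-2\eta$. Furthermore, every proper prefix $u$ of $v$ is settled and has $g_t(u)\ge\kappa$. Define
\[
\sigma_k=\min\{t: G_t(k)>\eta\},
\]
with $\sigma_k=\infty$ if there is no such $t\le N$. A depth $k\in\{1,\dots,n-1\}$ is \emph{good} if
\begin{enumerate}
\item[(i)] $\sigma_k\le N$;
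\item[(ii)] $W_t(k-1)\le\eta^2$ and $W_t(k)\le\eta^2$ for all $t$;
\item[(iii)] at most one node of depth $k$ is ever settled.
\end{enumerate}
Goodness is determined by $O^N$. Let $\beta$ be the number of depths in $\{0,\dots,n-1\}$ that are not good.

\begin{lemma}\label{lem:order}
We have
\begin{equation}\label{eq:bad}
\E\beta\le 2\Omega/\eta^2+4(\eta+\eps)n+3 .
\end{equation}
If $k$ is good, then the speaker of slot $\sigma_k$ is the owner of depth $k$, some node of depth $k$ is settled at time $\sigma_k-1$, and $\sigma_j<\sigma_k$ for all $j<k$.
\end{lemma}
\begin{proof}
If (i) fails, then $H_N(\pi_{k+1}\mid\pi^k)\ge\frac12$ by \eqref{eq:useful}. The expected number of such depths is thus at most $2H(\pi\mid O^N)\le 2+4\eps n$. By Doob's inequality, the expected number that violate (ii) is at most $2\Omega/\eta^2$.

For (iii), consider the first two distinct nodes of depth $k$ to become settled,	breaking ties arbitrarily. Each is identified at a stopping time. So for each of them, the probability that it exists and is not a prefix of $\pi$ is at most $2\eta$. They cannot both be prefixes, so (iii) fails with probability at most $4\eta$. Adding depth $0$ gives \eqref{eq:bad}.

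Now let $k$ be good, say even, and put $t=\sigma_k$. Since $G(k)$ changes in slot $t$, the agent is the speaker. As $W_t(k)\le\eta^2<\eta G_t(k)$, some node $v$ of depth $k$ has $b_t(v)>1-\eta$. The responder is the listener, so $b_{t-1}(v)=b_t(v)$. The parent $u$ of $v$ is a node of the responder, and it follows that $g_{t-1}(u)\ge\kappa$. Hence
\[
\eta^2\ge W_{t-1}(k-1)\ge\kappa\,(1-a_{t-1}(u)),
\]
and $a_{t-1}(v)=a_{t-1}(u)\ge1-\eta$. So $v$ is settled at time $t-1$. This gives $G_{t-1}(j)\ge\kappa>\eta$ for every $j<k$.
\end{proof}

\section{Binary Symmetric Noise - No Feedback}\label{sec:main}
The following is our main result.
\begin{theorem}\label{thm:main}
Let $p=p_A+p_B$. As $p\to0$,
\[
R(p_A,p_B)=1-\sqrt p+O(p^{4/7}).
\]
\end{theorem}
The maximal rate is thus $1-(1+o(1))\sqrt{2\alpha}$ in Example~\ref{ex:sym}, and $1-(1+o(1))\sqrt{\alpha}$ in Example~\ref{ex:renyi}. Throughout this section $p>0$ is sufficiently small, and
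\[
L=2\lceil 1/\sqrt p\,\rceil .
\]

\subsection{Discussion and Intuition}
Suppose the parties talk without coding, and insert one parity bit after every $L$ slots. The parity bits take a fraction $1/L$ of the time. Errors occur at an average rate of $p/2$ per slot. After an error the parties follow different branches of the tree until the next parity bit, which wastes $L/2$ slots on average. The total loss is $1/L+pL/4$, and our choice of $L$ brings it to its minimum $\sqrt p$.

The converse must exclude all other schemes, including those that hash, delay or anticipate their messages. It has three steps. First, Lemma~\ref{lem:order} shows that at a rate close to one, almost every slot reveals the next bit of the dialogue to an observer. Second, after a single error the parties hold records that differ in one position. As long as each record could also have arisen without any error, each party keeps revealing entries on a branch that the other has left. Third, the probability of this is at least one minus the redundancy, in bits, spent since the error. With redundancy $r$ per slot, an error therefore costs at least about $1/(2r)$ slots, and $r+p/(4r)\ge\sqrt p$.

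\subsection{Proof of Achievability}
Extend both tables by zeros to the infinite tree. Each party keeps a string of even length, his current version of the dialogue, with which his own table is always consistent. The parties are \emph{synchronized} if their strings are equal, and the common string is then a prefix of the dialogue. For a stretch of slots that starts synchronized, its \emph{progress} is the growth of the common string if it ends synchronized, and zero otherwise. No block below ever erases bits that were present at its start.

\emph{Frames.} A frame consists of $L$ alternating slots, the agent speaking first, followed by one more slot of the agent. By default the parties use the $L$ slots to extend their strings according to their tables. A party's \emph{record} of the frame is the sequence of $L$ bits he sent or received in these slots. In the last slot, the agent sends the parity of his record.

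Let $c=\lceil\log(1/p)\rceil$, so that $4c\le L<2^c$. Each frame has its own uniformly random \emph{alarm string} of $c$ bits, known to both parties. If the parity received in a frame disagrees with the responder's record, he sends the alarm string in his first $c$ slots of the next frame. The agent recognizes an alarm when the first $c$ bits he receives in a frame equal its alarm string.

A party who has sent or recognized an alarm uses his next $c$ slots to send his \emph{syndrome}. This is the bitwise sum modulo $2$ of the $c$-bit indices of the ones in his record of the previous frame. He then adds the two syndromes and reads the result as an integer $x$. If $1\le x\le L$, he restores the string he held just before the pair of slots containing slot $x$ of the previous frame. Otherwise he restores the string he held at the end of that frame. He then returns to the default behavior.

\emph{Checks.} A stretch of $T$ slots is checked as follows. Let $\ell=\lceil2\log T\rceil$. Each party applies a fresh common random function with $\ell$ output bits to his string, and sends every output bit $2\ell+1$ times. The other party decodes by majority. A party who sees a mismatch restores the string he held at the start of the stretch.

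Each majority vote fails with probability at most $(2\sqrt p)^{2\ell+1}\le4^{-\ell}$. So a failed vote or a hash collision has probability at most $2\ell4^{-\ell}+2^{-\ell}\le2/T^2$. In their absence, a checked stretch that starts synchronized also ends synchronized, and keeps its progress. The check takes $O(\log^2T)$ slots.

\emph{Blocks of level $0$.} Such a block consists of $m=\lceil p^{-1/6}\rceil$ frames, then the first $4c$ slots of one more frame, and then a check. No alarm is sent or recognized in its first frame. Note that $mL=\Theta(p^{-2/3})$.

Call the block exceptional if it has two or more errors in the $m$ frames, an error in the last $4c$ slots, a false alarm, or a failed check. When no alarm is being sent, the first $c$ bits received in a frame are independent of its alarm string. The block is therefore exceptional with probability
\[
O\big((pmL)^2+pc+m2^{-c}+(mL)^{-2}\big)=O(p^{2/3}).
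\]
Suppose the block starts synchronized and is not exceptional. If it has no error, its progress is at least $mL$. If its one error is in slot $x\le L$ of a frame, the two records differ exactly at $x$. The parity then disagrees, the syndromes reveal $x$, and the progress is at least $mL-(L-x+2)-4c$. An error in a parity bit costs at most $4c$.

Let $T_0$ be the length of the block, and let $\gamma_0$ be the infimum of its expected progress over all tables and synchronized starts. We have shown that
\[
\gamma_0\ge mL-m\left(\frac{pL^2}{4}+O(pLc)\right)-O(p^{2/3}mL),\qquad T_0=m(L+1)+O(c^2).
\]
Since $1/L+pL/4=\sqrt p+O(p)$, this gives
\begin{equation}\label{eq:level0}
\gamma_0/T_0\ge1-\sqrt p-O(p^{2/3}c^2).
\end{equation}

\emph{Higher levels.} A block of level $j+1$ consists of two blocks of level $j$, followed by a check of the whole stretch. Define $T_j$ and $\gamma_j$ as before. A block of level $j$ loses synchronization with probability $O(T_j^{-2})$, and its progress lies in $[0,T_j]$. Hence
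\[
T_{j+1}=2T_j+O(\log^2T_j),\qquad \gamma_{j+1}\ge2\gamma_j-O(1/T_j).
\]
The $T_j$ grow geometrically, so $\gamma_j/T_j\ge\gamma_0/T_0-O(\log^2T_0/T_0)$. Thus \eqref{eq:level0} holds at every level, with a larger absolute constant.

Given $n$, choose $j$ with $T_j=\Theta(\sqrt n)$ and run $\lceil(1+p)n/\gamma_j\rceil$ blocks of level $j$. As $n\to\infty$, the probability that any of them loses synchronization tends to zero. By Azuma's inequality, so does the probability that the total progress is less than $n$. Each party outputs the first $n$ bits of his string. The rate is at least $1-\sqrt p-O(p^{2/3}\log^2(1/p))$, as required. \qed

\subsection{Proof of Converse}
It suffices to consider a scheme with
\[
n/N\ge1-\sqrt p,\qquad \eps\le p,\qquad n\ge p^{-2}.
\]
Let the observer see $O_t=(X_t,Z_t)$, which has the three properties of Section~\ref{sec:obs}. We call a value of $O^t$ of positive probability a \emph{history}. Define the redundancy of slot $t$ and the total redundancy by
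\[
\rho_t=1-H(X_t\mid O^{t-1}),\qquad \Delta=\sum_{t=1}^N\rho_t .
\]
The noise is independent of the tables, so $I(A,B;O^N)\le N-\Delta$. Lemma~\ref{lem:budget} then gives $0\le\Omega+\Delta\le N-n+3pn$. In particular $n\le2N$, and
\begin{equation}\label{eq:upper}
\Omega+\Delta\le N-n+6pN=O(\sqrt p\,N).
\end{equation}
We will prove that $\Omega+\Delta\ge(\sqrt p-O(p^{4/7}))N$, which implies the converse. Set
\[
\eta=p^{1/6},\qquad J=4\lceil\log(1/\eta)\rceil,\qquad \kappa'=\kappa(1-4\eta)=1-O(p^{1/7}).
\]

\medskip\noindent\emph{Step 1: Most slots reveal the next bit.}
Call slot $t$ a \emph{link} if there are good depths $k,k+1$ with $\sigma_k=t$ and $\sigma_{k+1}=t+1$. By Lemma~\ref{lem:order}, the map $k\mapsto\sigma_k$ is strictly increasing on the good depths, so it misses exactly $N-n+\beta$ slots. A slot $t<N$ is a link unless $t$ is missed, or $t+1$ is missed, or $t=\sigma_k$ with $k$ good and $k+1$ not good. So at most $2(N-n)+3\beta+1$ slots are not links.

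Call slot $t$ \emph{regular} if $t,\dots,t+J-1$ are all links. There are then good depths $k,\dots,k+J$ with $\sigma_{k+l}=t+l$ for $0\le l\le J$. Let $\xi_t$ be the probability that $t$ is not regular. By \eqref{eq:bad} and \eqref{eq:upper} we have $\E\beta=O(p^{1/6}N)$. Using also the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:xi}
\sum_t\xi_t=O(Jp^{1/6}N)=O(p^{1/7}N),\qquad \sum_t\sqrt{\xi_t}=O(p^{1/14}N).
\end{equation}

\medskip\noindent\emph{Step 2: An unnoticed error causes waste.}
Call slot $t$ \emph{lost} if some depth $k$ has $\sigma_k=t$ and $W_t(k)\ge\kappa'$. Distinct lost slots correspond to distinct depths. So Doob's inequality gives
\begin{equation}\label{eq:lost}
\sum_t\Pr(t\text{ is lost})\le\Omega/\kappa' .
\end{equation}

Fix slots $i,t$ with $i+J<t<i+L$, and a history $f$ of the first $i-1$ slots. Let $\mathcal E_0$ be the event that $Z_i=\dots=Z_t=0$. Let $\mathcal E_{i,t}$ be the event that $Z_i=1$ and $Z_{i+1}=\dots=Z_t=0$. For a binary string $z=(z_i,\dots,z_t)$, let $z'$ be $z$ with its first bit flipped.

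Let $\mu_A(z)$ be the probability, given $f$, that the agent's table makes him send $z_s$ in each of his slots $s\in[i,t]$, when he receives $z_s$ in each of the others. Define $\mu_B(z)$ in the same way for the responder. Since the tables are independent given $f$, we have two facts.
\begin{itemize}
\item Given $f$ and $\mathcal E_0$, both parties record $z$ with probability $\mu(z)=\mu_A(z)\mu_B(z)$. We call this the \emph{clean history} $z$.
\item Given $f$ and $\mathcal E_{i,t}$, the agent records $z$ and the responder records $z'$ with probability $\mu_A(z)\mu_B(z')$. We call this the \emph{noisy history} $z$.
\end{itemize}
In the noisy history $z$, at every time up to $t$, the posterior of $A$ is the same as in the clean history $z$. The posterior of $B$ is the same as in the clean history $z'$. Indeed, in each case it is the posterior given $f$, restricted to the tables that reproduce the party's own record so far.

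Call $z$ \emph{typical} if $\mu(z)>0$ and the clean history $z$ extends to a history of all $N$ slots in which both $i$ and $t$ are regular.

\begin{lemma}\label{lem:paste}
If $z$ and $z'$ are both typical, then slot $t$ is lost in the noisy history $z$.
\end{lemma}
\begin{proof}
Assume that the agent speaks in slot $t$. The other case follows by exchanging the parties and exchanging $z$ with $z'$. Unprimed quantities refer to an extension of the clean history $z$ in which $i$ and $t$ are regular, and primed ones to such an extension for $z'$.

We first show that the two clean histories take different branches in slot $i$. Let $j$ be the good depth with $\sigma_j=i$. By Lemma~\ref{lem:order} it is the least depth with $\sigma_j\ge i$, so it is determined by $f$. The depths $j,\dots,j+J$ are therefore good in both extensions. Let $u$ be the node of depth $j$ that is settled at time $i-1$.

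Since $\sigma_{j+1}=i+1$, a node of depth $j+1$ is settled at time $i$. Its parent is settled too, so by (iii) this node is a child $ue$ of $u$. In the same way, a child $ue'$ is settled at time $i$ in the primed history. The two histories cover both values of $X_i$, and $Z_i$ does not affect the posterior at time $i$. So $a_{i-1}$ is a weighted average of $a_i$ and $a_i'$, and likewise for $b$. If $e=e'$, then $ue$ would already be settled at time $i-1$. This would give $G_{i-1}(j)\ge\kappa$, contrary to $\sigma_j=i$. Hence $e\ne e'$.

Next, let $k$ be the good depth with $\sigma_k=t$. It belongs to the agent, and $k>j+J$ because $t>\sigma_{j+J}$. Since $\sigma_{k+1}=t+1$, a node of depth $k+1$ is settled at time $t$. Let $v$ be its parent. Then $g_t(v)\ge\kappa$, and $v$ extends $ue$ by (iii). The same reasoning shows that $ue'$ is settled at time $t$ in the primed history. Therefore
\begin{equation}\label{eq:off}
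a'_t(v^l)\,b'_t(v^l)\le2\eta\qquad\text{for } j<l\le k .
\end{equation}

We claim that $b'_t(v)\le4\eta$. Suppose not, and let $l$ be any of the $J/2$ odd numbers in $[j+1,j+J]$. Then $b'_t(v^l)>4\eta$, and so $a'_t(v^l)\le\frac12$ by \eqref{eq:off}. Put $x_l=b'_t(v^{l+1})/b'_t(v^l)$. Since depth $l$ is good,
\[
\eta^2\ge w'_t(v^l)\ge\tfrac12\cdot4\eta\,(1-h(x_l)),
\]
which forces $x_l\le0.6$. Multiplying these ratios gives $b'_t(v)\le0.6^{J/2}\le\eta$, a contradiction.

Finally, consider the noisy history. The values $G_s(k)$ for $s\le t$ depend only on the posterior of $A$, so $\sigma_k=t$ there as well. Its value of $W_t(k)$ is at least $(1-b'_t(v))\,g_t(v)\ge\kappa'$.
\end{proof}

\medskip\noindent\emph{Step 3: Noticing an error takes redundancy.}
\begin{lemma}\label{lem:survive}
For $i+J<t<i+L$ and $t\le N$,
\[
\Pr(t\text{ is lost},\ \mathcal E_{i,t})\ge p_i\Big(1-pL-\sum_{s=i}^t\rho_s-2\sqrt{\xi_i}-2\sqrt{\xi_t}\Big).
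\]
\end{lemma}
\begin{proof}
We may assume $p_i>0$. Fix $f$. Let $\mathcal T$ be the set of $z$ for which $z$ and $z'$ are both typical, and let $\nu$ be the $\mu$-probability that $z$ is not typical. The set $\mathcal T$ is invariant under $z\mapsto z'$, so
\begin{align}
\Pr(t\text{ is lost}\mid f,\mathcal E_{i,t})
&\stackrel{(\mathrm a)}{\ge}\sum_{z\in\mathcal T}\frac{\mu_A(z)\mu_B(z')+\mu_A(z')\mu_B(z)}2\notag\\
&\stackrel{(\mathrm b)}{\ge}\sum_{z\in\mathcal T}\sqrt{\mu(z)\mu(z')}\notag\\
&\stackrel{(\mathrm c)}{\ge}\sum_{z}\sqrt{\mu(z)\mu(z')}-2\sqrt\nu\notag\\
&\stackrel{(\mathrm d)}{\ge}H_\mu(z_i\mid z_{i+1},\dots,z_t)-2\sqrt\nu\notag\\
&\ge1-\big[(t-i+1)-H(\mu)\big]-2\sqrt\nu .\label{eq:chain}
\end{align}
Here (a) is Lemma~\ref{lem:paste}, (b) is the inequality of arithmetic and geometric means, and (c) is the Cauchy--Schwarz inequality. For (d), pair $z$ with $z'$ and apply $2\sqrt{x(1-x)}\ge h(x)$ to $x=\mu(z)/(\mu(z)+\mu(z'))$.\footnote{The difference of the two sides vanishes at $0$ and at $\frac12$, and has zero derivative at $\frac12$. Its second derivative changes sign once on $(0,\frac12)$, from negative to positive. So the difference is nonnegative.}

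Now average over $f$, which is independent of both $\mathcal E_0$ and $\mathcal E_{i,t}$. By the chain rule, the average of the bracket in \eqref{eq:chain} equals
\[
\sum_{s=i}^t\E\big[1-H_{s-1}(X_s)\,\big|\,\mathcal E_0\big]\le\frac1{1-pL}\sum_{s=i}^t\rho_s .
\]
The inequality holds because the integrands are nonnegative and $\Pr(\mathcal E_0)\ge1-pL$. Similarly, the average of $\nu$ is at most
\[
\Pr(i\text{ or }t\text{ is not regular}\mid\mathcal E_0)\le\frac{\xi_i+\xi_t}{1-pL}.
\]
Apply Jensen's inequality to $\sqrt\nu$, and multiply by $p_i(1-pL)\le\Pr(\mathcal E_{i,t})$.
\end{proof}

\medskip\noindent\emph{Step 4: Summation.}
Let $\mathcal I$ be the union of those pairs $\{2m-1,2m\}\subseteq[1,N-L]$ whose two slots have different speakers. The values $p_i$ in each such pair add up to $p$. If slots $2m-1$ and $2m$ have the same speaker, then $2m-1$ is never a link, by Lemma~\ref{lem:order}, and so $\xi_{2m-1}=1$. Thus \eqref{eq:xi} gives
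\[
\sum_{i\in\mathcal I}p_i\ge p\Big(\frac N2-L-\sum_t\xi_t\Big)=\frac{pN}2\big(1-O(p^{1/7})\big).
\]
Sum Lemma~\ref{lem:survive} over $i\in\mathcal I$ and over the $L-J-1$ values of $t$ with $i+J<t<i+L$. For a fixed $t$ the events $\mathcal E_{i,t}$ are disjoint, so by \eqref{eq:lost} the left sides add up to at most $\Omega/\kappa'$. On the right, the coefficient of $-\rho_s$ is at most
\[
\sum_{i\in\mathcal I,\ s-L<i\le s}p_i\,(i+L-s)\le p\big[(L+1)+(L-1)+\dots+1\big]=\frac{p(L+2)^2}4 .
\]
By \eqref{eq:xi}, the square-root terms contribute at most $4pL\sum_t\sqrt{\xi_t}=O(p^{1/14}pLN)$. Altogether,
\[
\frac{\Omega}{\kappa'}\ge\frac{pLN}2\big(1-O(p^{1/14})\big)-\frac{p(L+2)^2}4\,\Delta .
\]
Now $pL/2\ge\sqrt p$ and $p(L+2)^2/4=1+O(\sqrt p)$, while $\Omega$ and $\Delta$ are $O(\sqrt p\,N)$. Hence
\[
\Omega+\Delta\ge\big(\sqrt p-O(p^{4/7})\big)N .
\]
Comparing with \eqref{eq:upper} gives $n/N\le1-\sqrt p+O(p^{4/7})$. This completes the proof of Theorem~\ref{thm:main}. \qed

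\begin{remark}
The absence of feedback is used in one place. In Step~2, the speaker of slot $i$ behaves in the noisy history exactly as in a clean one, because he does not see $Z_i$. With feedback he can raise an alarm at once, and the rate $1-O(h(\alpha))$ becomes achievable in Example~\ref{ex:sym} \cite{GH}.
\end{remark}

\section{General Noise - Perfect Feedback}\label{sec:fb}
We now give the parties the advantages enjoyed by the agent of \cite{KSJ}, and show that capacity remains out of reach.

\subsection{Setting and Preliminaries}
Let $\{P_q(y|x)\}$ be a family of binary-input channels with capacities $C(q)$, and put
\[
C=\sup_qC(q),\qquad C_1=\sup_q\max_{x\ne x'}D\big(P_q(\cdot|x)\,\|\,P_q(\cdot|x')\big).
\]
Assume that $C>0$ and $C_1<\infty$, and let $\lambda=C_1/C$. By convexity of divergence, $\lambda\ge1$. Both parties see every channel output $Y_t$. The speaker and the parameter $q$ in each of the $N$ slots may depend on the past outputs and on the common randomness.

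This setting contains a two-target version of the search problem in \cite{KSJ}. Write $A$ and $B$ as the leading binary digits of two targets, located in two separate unit intervals. At each step a searcher chooses one interval and a set $S$ in it, and observes the presence of that target through $P_{|S|}$. His goal is to find $\pi$.

\subsection{Main result for perfect feedback}
\begin{theorem}\label{thm:fb}
In this setting, the maximal rate is at most $C/(1+2^{-24\lambda})$.
\end{theorem}
\begin{corollary}
There is an absolute constant $c_0>0$ such that, for all $\alpha\in(0,\frac12)$,
\[
R(\alpha,\alpha)\le(1-c_0\sqrt\alpha)\,(1-h(\alpha)).
\]
\end{corollary}
For $\alpha$ below some $\alpha_0>0$, the corollary follows from Theorem~\ref{thm:main}, because $h(\alpha)=o(\sqrt\alpha)$. On $[\alpha_0,\frac12)$ it follows from Theorem~\ref{thm:fb}. Indeed, $\lambda$ is continuous there and tends to $4$ as $\alpha\to\frac12$, so it is bounded.

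\subsection{Proof of Converse}
The idea is that, by Lemma~\ref{lem:order}, each bit must be made reliable before the next one is started, and making a single bit reliable takes time.

Take $O_t=Y_t$ and $\eta=2^{-10\lambda}$. If the theorem fails, there are schemes with $n\to\infty$, $\eps\to0$ and
\[
NC\le(1+2^{-24\lambda})\,n\le(1+\eta^2/16)\,n .
\]
Since $I(A,B;Y^N)\le NC$, Lemma~\ref{lem:budget} gives $\Omega\le(\eta^2/16+o(1))n$. By \eqref{eq:bad}, $\E\beta\le n/4$ for large $n$.

Let $\tau_k$ be the first time at which a node of depth $k$ is settled, or $N$ if there is none. These are stopping times, nondecreasing in $k$. Fix $k\le n-2$, and put
\[
r_t=\Pr(\pi_{k+1}=1\mid\F_t),\qquad \psi(r)=(2r-1)\log\frac r{1-r}\ge0 .
\]
Let $Q_e$ be the law of $Y_t$ given $\F_{t-1}$ and $\pi_{k+1}=e$. Both $Q_0$ and $Q_1$ are mixtures of the two rows of the channel used in slot $t$. As in \cite{Burnashev}, Bayes' rule and convexity give
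\[
\E[\psi(r_t)\mid\F_{t-1}]-\psi(r_{t-1})=r_{t-1}D(Q_1\|Q_0)+(1-r_{t-1})D(Q_0\|Q_1)\le C_1 .
\]

Let $\mathcal U$ be the event $G_{\tau_k}(k)\le\eta$, which is determined at time $\tau_k$. On $\mathcal U$ we have $h(r_{\tau_k})\ge1-\eta$ by \eqref{eq:useful}, and hence $\psi(r_{\tau_k})\le1$.

Suppose $k$ and $k+1$ are both good. By Lemma~\ref{lem:order}, $\tau_k<\sigma_k$, so $\mathcal U$ occurs. By the same lemma, a node of depth $k+1$ is settled at time $\tau_{k+1}$. Thus $\psi(r_{\tau_{k+1}})\ge\psi(2\eta)\ge\frac12\log(1/\eta)=5\lambda$. Optional stopping now gives
\[
C_1\,\E[\tau_{k+1}-\tau_k]\ge\E\big[(\psi(r_{\tau_{k+1}})-\psi(r_{\tau_k}))\mathbf 1_{\mathcal U}\big]\ge5\lambda\Pr(k\text{ and }k+1\text{ are good})-1 .
\]
Summing over $0\le k\le n-2$, we obtain
\[
C_1N\ge5\lambda(n-1-2\E\beta)-n\ge(1.5-o(1))\lambda n .
\]
But $C_1N=\lambda NC\le1.01\lambda n$, a contradiction. \qed

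\section{Conclusions and Further Research}\label{sec:concl}
A search that adapts at every bit cannot be run at Shannon capacity, even with feedback, whenever $C_1<\infty$. Without feedback, over binary symmetric channels at low noise, the loss is $(1+o(1))\sqrt{p_A+p_B}$. To first order, the best scheme talks without coding and inserts a single parity bit at regular intervals.

Several questions remain. The maximal rate at a fixed noise level is unknown, with or without feedback, and we did not optimize the error term in Theorem~\ref{thm:main} or the constant in Theorem~\ref{thm:fb}. The converse in Theorem~\ref{thm:main} assumes a predetermined order of speakers; it does not cover models in which each party decides from his own noisy record whether to speak or to listen. Finally, against a fully adversarial channel, with no common randomness hidden from it, Haeupler \cite{Haeupler} conjectured a loss of order $\sqrt{\alpha\log\log(1/\alpha)}$. Our converse accounts only for the factor $\sqrt\alpha$.

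\end{document}
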